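\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\dv}{div}

\title[Null controllability for measurable metrics]{Null controllability of the heat equation for measurable metrics in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the heat equation of a bounded measurable Riemannian metric on a closed surface is null controllable from every open set in every positive time. More generally, this holds for $\mu\partial_t-\dv A\nabla$ with measurable $\mu$ and $A$ whenever $\det A\in W^{1,q}$, $q>2$, and also on planar domains bounded by quasicircles. We work in isothermal coordinates for the metric adapted to the operator, where its roughness is carried by one $L^p$ density. The main new tool is a Carleman weight for such densities, obtained by solving a nonlinear Poisson equation.
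\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The heat equation on a smooth compact connected manifold $X$ can be brought to rest, in as short a time as one likes, by a source acting on any non-empty open set $\omega$. This null controllability theorem is due to Lebeau and Robbiano \cite{LR95} and to Fursikov and Imanuvilov \cite{FI96}. Behind the first proof lies the spectral inequality
\begin{equation}\label{eq:spectral}
 \|u\|_{L^2(X)}\le e^{C\Lambda^\theta}\|u\|_{L^2(\omega)},\qquad \Lambda\ge1,
\end{equation}
for sums $u$ of eigenfunctions with eigenvalues at most $\Lambda$. It holds with $\theta=1/2$, see \cite{JL99}. Any exponent $\theta<1$ suffices for null controllability, because the heat flow damps the remaining frequencies by $e^{-\Lambda t}$.

We are concerned with the equation
\begin{equation}\label{eq:heat}
 \mu\,\partial_t y-\dv A\nabla y=\mu 1_\omega f,\qquad y(0)=y_0,
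\end{equation}
where $\mu(x)$ is a real function and $A(x)$ is a real symmetric matrix, both measurable, with
\begin{equation}\label{eq:elliptic}\tag{E}
 \mu(x)\eqsim1,\qquad \langle A(x)\xi,\xi\rangle\eqsim|\xi|^2 .
\end{equation}
It is a long-standing problem how much more regularity null controllability requires; see the survey \cite{Zua07}. In one dimension none is needed, as Alessandrini and Escauriaza \cite{AE08} proved using a change of variable and quasiconformal maps. In all dimensions Lipschitz coefficients suffice, see \cite{BM23}, and one can allow jumps across a smooth interface \cite{DOP02,LRR10}. In dimension three and higher, H\"older continuity is not enough, since eigenfunctions may then have compact support \cite{Fil01}.

In dimension two that obstruction is absent, as unique continuation holds for measurable coefficients \cite{Ale12}. Still, apart from cases with a product structure, the positive results known to us require piecewise Lipschitz leading coefficients. The boundary causes a similar difficulty. Even for the Laplacian, the result of \cite{AEWZ14} on Lipschitz domains assumes that they are locally star-shaped.

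We approach the problem through an idea that Brocchi and Ros\'en \cite{BR24} used for Kato square root estimates. They regard $-(1/\mu)\dv A\nabla$ as a weighted Laplacian for the metric $g=\mu A^{-1}$, and move it to a smooth manifold by a Sobolev homeomorphism. In two dimensions their weight $\mu/\sqrt{\det g}$ equals
\[
 \nu=\sqrt{\det A}.
\]
We prove that in two dimensions \emph{no regularity of $g$ is needed}. If \eqref{eq:elliptic} holds and
\begin{equation}\label{eq:det}\tag{D}
 \nu\in W^{1,q}(X)\quad\text{for some }q>2,
\end{equation}
then \eqref{eq:spectral} holds with some $\theta<1$, and \eqref{eq:heat} is null controllable in every positive time. These are Theorem~\ref{thm:spectral} and Corollary~\ref{cor:control}. On a closed surface one can take any $\theta>2K/(2K+1)$, where $K^2$ bounds the ratio of the eigenvalues of $A$.

Since $\nu=1$ for a Laplace--Beltrami operator, this settles the problem for all bounded measurable Riemannian metrics on closed surfaces. It also settles it for the Dirichlet and Neumann Laplacians on all bounded planar Lipschitz domains, and on fractal domains such as the von Koch snowflake. We do not settle the case where $\det A$ is itself merely measurable.

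In isothermal coordinates for $g$, the operator becomes $-(1/w)\dv\nu\nabla$ with a density $w\in L^p$, where $p>1$ may be arbitrarily close to $1$. A sum of eigenfunctions then gives a vector-valued solution of
\begin{equation}\label{eq:system}
 -\dv\nu\nabla U=\Lambda w\,SU,\qquad \|S\|\le1,
\end{equation}
with a constant, non-normal operator $S$. We need to propagate smallness for \eqref{eq:system} at a cost $\exp(C\Lambda^\theta)$ with $\theta<1$. The Carleman estimates for $L^p$ potentials of Davey and Zhu \cite{DZ18} give an exponent below $1$ only when $p>2$, which corresponds to $K<2$. The sharper planar results in \cite{LMNN,LBS24} use the nodal set of a single real solution, and do not apply to systems.

Our solution is to adapt the Carleman weight $e^\Psi$ to $w$. A multiplier turns the large values of $w$ into a drift, which we absorb by making $\Delta\Psi$ large where the drift is large. The remaining values of $w$ are absorbed where $|\nabla\Psi|$ is large. These demands conflict, since adding mass to $\Delta\Psi$ creates critical points of $\Psi$. We therefore solve an equation of the form
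\[
 \Delta\Psi=f+(k^2-|\nabla\Psi|^2)_+
\]
in Appendix~\ref{app:weights}, and show that the last term increases the total mass by at most a logarithmic factor.

Several ingredients have precedents. Shargorodsky and Sobolev \cite{SS03} used isothermal coordinates for measurable matrices with regular determinant in periodic spectral problems. Multipliers close to $1$ are central in \cite{LMNN}, and our length scale is of the Fefferman--Phong type used in \cite{She95}. Carleman weights with many prescribed singularities go back to Donnelly and Fefferman \cite{DF90}. The logarithmic integral in Lemma~\ref{lem:entropy} is modelled on the one used for Green's functions by Jones and Wolff \cite{JW88}.

\section*{Preliminaries}

\subsection*{Notations}
We identify $\mathbb R^2$ with $\mathbb C$ and write $B_r=B(0,r)$ for discs. The letter $H$ denotes a finite-dimensional real Hilbert space, and $S$ a linear operator on $H$ with $\|S\|\le1$. Differential operators act componentwise on $H$-valued functions. Constants $C$, and those hidden in $\lesssim$ and $\eqsim$, may depend on the coefficients, exponents and sets involved. They never depend on $\Lambda$, $H$, $S$, the solution, or the Carleman parameter $N$.

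\subsection{The operator}
Throughout, $X$ is one of the following.
\begin{itemize}
\item[(I)] A closed connected surface, with a smooth Riemannian metric that defines $\nabla$, $\dv$ and the area.
\item[(II)] A bounded planar domain whose boundary is a finite union of disjoint quasicircles. This includes all bounded Lipschitz domains.
\end{itemize}
We let $L=-(1/\mu)\dv A\nabla$ be the non-negative self-adjoint operator in $L^2(X,\mu)$ given by the form $\int\langle A\nabla u,\nabla u\rangle$ on $H^1(X)$. In case (II) this is the Neumann operator, and we also allow the Dirichlet form domain $H^1_0(X)$. All $L^2$ norms on $X$ are taken with the weight $\mu$. We fix $K\ge1$ such that the ratio of the eigenvalues of $A(x)$ is at most $K^2$.

\subsection{Local estimates}
We use the standard theory of scalar equations with measurable coefficients \cite[Chapter 8]{GT}, \cite[Chapter 4]{HL}. If $|\dv A\nabla U|\le W|U|$, then $-\dv A\nabla|U|\le W|U|$ weakly, as one sees by differentiating $(|U|^2+\varepsilon)^{1/2}$. Local boundedness of subsolutions therefore gives, for $p>1$,
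\begin{equation}\label{eq:moser}
 \sup_{B(x,s/2)}|U|\lesssim s^{-1}\|U\|_{L^2(B(x,s))}
 \quad\text{if}\quad s^{2-2/p}\|W\|_{L^p(B(x,s))}\le1 .
\end{equation}

\subsection{Quasiconformal maps}
We need three facts.
\begin{itemize}
\item[(Q1)] If $G$ is a measurable symmetric matrix field on $\mathbb R^2$ with determinant $1$ and eigenvalues in $[1/K,K]$, there is a $K$-quasiconformal homeomorphism $\rho$ of $\mathbb R^2$ with $d\rho^*d\rho=J_\rho G$. Quasiconformal maps preserve $H^1_{\rm loc}$, and the chain rule and the change of variables formula hold for them \cite[Chapters 3 and 5]{AIM}.
\item[(Q2)] The Jacobian of a $K$-quasiconformal map belongs to $L^p_{\rm loc}$ for all $p<K/(K-1)$ \cite{Ast94}.
\item[(Q3)] A quasiconformal map between two domains, each bounded by finitely many disjoint quasicircles, extends to a quasiconformal homeomorphism of the sphere \cite[Chapter II, \S8]{LV73}.
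\end{itemize}

\subsection{Waves and controls}
The operator $L$ satisfies the Davies--Gaffney estimates, and hence has finite speed of propagation \cite{CS08}. For open sets $\omega'\Subset\omega\subseteq X$ there is thus $c\in(0,1]$ with
\begin{equation}\label{eq:speed}
 1_{\omega'}\cos(s\sqrt L)1_{X\setminus\omega}=0\qquad\text{for }|s|\le c .
\end{equation}
We also use the abstract Lebeau--Robbiano theorem of Miller \cite{Mil10}. If a non-negative self-adjoint operator $L$ satisfies \eqref{eq:spectral} with some $\theta\in(0,1)$, then for $0<T\le1$ and all $u\in L^2(X)$,
\begin{equation}\label{eq:obs}
 \|e^{-TL}u\|^2_{L^2(X)}\le \exp\big(CT^{-\theta/(1-\theta)}\big)\int_0^T\|e^{-tL}u\|^2_{L^2(\omega)}\,dt .
\end{equation}

\section{One unbounded density on a disc}\label{sec:disc}

In this section we study \eqref{eq:system} on $B_1$, assuming that
\begin{equation}\label{eq:localhyp}
 \nu\eqsim1,\qquad \nu\in W^{1,q}(B_1),\qquad 0\le w\in L^p(B_1),
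\end{equation}
where $2<q<\infty$ and $1<p<\infty$. We extend $w$ by zero, and extend $\nu$ to $\mathbb R^2$ so that $\nu\eqsim1$ and $\nabla\nu\in L^q$. We may assume that $\Lambda$ is large, since $\Lambda$ can be increased by shrinking $S$.

Fix $\theta>2p/(3p-1)$, choose $1<a<\min(p,2)$ with $2p/(3p-a)<\theta$, and set
\[
 k=\Lambda^{2p/(3p-a)},\qquad W=\Lambda w\,1_{\{\Lambda w>k^{3/2}\}} .
\]
Then $k\log^2k\lesssim\Lambda^\theta$ and $0\le\Lambda w-W\le k^{3/2}$. Moreover
\begin{equation}\label{eq:W}
 \|W\|_a^a\le k^{-\frac32(p-a)}\Lambda^p\|w\|_p^p\lesssim k^a .
\end{equation}
We first find a variable length $1/m$ at which $W$ is a small perturbation.

\begin{lemma}\label{lem:scale}
There is a Lipschitz function $m$ on $\mathbb R^2$ with
\[
 k^{1/2}\le m\le k^C,\qquad |\nabla m|\le m^2,\qquad \int_{B_1}m^2\lesssim k,
\]
such that the resolvent $R=(m^2-\dv\nu\nabla)^{-1}$ on $\mathbb R^2$ satisfies $0\le RW\le1/4$.
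\end{lemma}

\begin{proof}
For a small constant $\varepsilon>0$, let $r(x)$ be the largest $s\le k^{-1/2}$ such that
\[
 s^{2-2/a}\|W\|_{L^a(B(x,s))}\le\varepsilon ,
\]
and let $m=1/r$. The condition passes to subdiscs, so $r(y)\ge r(x)-|x-y|$. Thus $r$ is $1$-Lipschitz and $|\nabla m|\le m^2$. By \eqref{eq:W}, $m\le k^C$. If $r(x)<k^{-1/2}$, equality holds above at $s=r(x)$. Hence
\[
 m^2\le k+C\varepsilon^{-1}(\mathcal M W^a)^{1/a},
\]
where $\mathcal M$ is the Hardy--Littlewood maximal operator. Kolmogorov's inequality gives $\int_{B_1}(\mathcal MW^a)^{1/a}\lesssim\|W\|_a\lesssim k$.

The function $\psi=RW\in H^1(\mathbb R^2)$ is non-negative and continuous. It tends to zero at infinity, being a square integrable subsolution outside $B_1$. Let it attain its maximum $\psi_*$ at $x_0$. Put $r=r(x_0)$, $B=B(x_0,r/2)$ and $B'=B(x_0,r/4)$, so that $m\eqsim1/r$ on $B$. Let $R_B$ be the Dirichlet resolvent of the same operator on $B$. The function $\psi_*-\psi\ge0$ solves the equation with right-hand side $\psi_*m^2-W$. The comparison principle, evaluated at $x_0$, gives
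\begin{equation}\label{eq:compare}
 \psi_*\,R_B(m^21_{B'})(x_0)\le R_BW(x_0).
\end{equation}

After rescaling $B$ to the unit disc, the operator has ellipticity constants and potential bounded independently of $k$ and $\varepsilon$. The $L^\infty$ estimate for the Dirichlet problem bounds the right-hand side of \eqref{eq:compare} by $Cr^{2-2/a}\|W\|_{L^a(B)}\le C\varepsilon$. For $\eta=R_B(m^21_{B'})\ge0$ we have
\[
 \int_{B'}m^2\eta=\sup_{0\ne\varphi\in H^1_0(B)}
 \frac{\big(\int_{B'}m^2\varphi\big)^2}{\int_B(\nu|\nabla\varphi|^2+m^2\varphi^2)}\gtrsim1,
\]
by testing with a cut-off function. The weak Harnack inequality yields $\eta(x_0)\gtrsim1$. Thus $\psi_*\le C\varepsilon$ with $C$ independent of $\varepsilon$, and we fix $\varepsilon=1/(4C)$.
\end{proof}

Next we trade $W$ for a drift.

\begin{lemma}\label{lem:multiplier}
There are $q_1>2$, a constant $C_*$ and a function $b\ge0$ with
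\[
 \|b\|_{L^2(B_1)}^2\lesssim k,\qquad \|b\|_{L^{q_1}(B_1)}\le k^C,
\]
with the following property. For every bounded solution $U\in H^1_{\rm loc}(B_1;H)$ of \eqref{eq:system} there is $V\in W^{2,2}_{\rm loc}(B_1;H)$ such that $|V|\eqsim|U|$, $|\nabla V|\lesssim|\nabla U|+b|U|$ and
\begin{equation}\label{eq:drift}
 |\Delta V|\le b|\nabla V|+C_*(k^{3/2}+m^2)|V| .
\end{equation}
\end{lemma}

\begin{proof}
Let $\psi_0=1$ and $\psi_n=R(W\psi_{n-1})$. Since $R$ preserves positivity, Lemma~\ref{lem:scale} gives $0\le\psi_n\le4^{-n}$. Testing the equation for $\psi_n$ with $\psi_n$, we get
\[
 \|\nabla\psi_n\|_2^2\lesssim\int W\psi_{n-1}\psi_n\lesssim16^{-n}k,\qquad n\ge1.
\]
Put $a_1=\min(a,2q/(q+2))\in(1,2)$ and $q_1=2a_1/(2-a_1)\in(2,q]$. From
\[
 \Delta\psi_n=\nu^{-1}\big(m^2\psi_n-W\psi_{n-1}-\nabla\nu\cdot\nabla\psi_n\big)
\]
and the Calder\'on--Zygmund estimate, $\psi_n$ has norm at most $4^{-n}k^C$ in $W^{2,a_1}(B_1)$, and hence also in $W^{1,q_1}(B_1)$. So
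\[
 b=C\Big(|\nabla\nu|+\sum_{n\ge1}|\nabla\psi_n|\Big)
\]
has the stated bounds.

Define $\Phi=\sum_{n\ge0}\psi_nS^n$. Then $\|\Phi-I\|\le1/3$ and
\[
 -\dv\nu\nabla\Phi=WS\Phi-m^2(\Phi-I).
\]
Let $V=\Phi^{-1}U$. The bounds for $|V|$ and $|\nabla V|$ are clear. As for $\psi_n$, we have $U\in W^{2,a_1}_{\rm loc}$. In two dimensions this space is an algebra of continuous functions, and $V\in W^{2,a_1}_{\rm loc}$ too. The product rule for $U=\Phi V$ gives
\[
 \Phi\,(\nu\Delta V+\nabla\nu\cdot\nabla V)
 =-(\Lambda w-W)SU-m^2(\Phi-I)V-2\nu\nabla\Phi\cdot\nabla V,
\]
which implies \eqref{eq:drift}.

Finally, if $\nabla V\in L^t_{\rm loc}$, then $\Delta V\in L^{t_1}_{\rm loc}$ with $1/t_1=1/t+1/q_1$. As long as $t_1<2$, Sobolev embedding lowers $1/t$ by $1/2-1/q_1>0$. After finitely many steps we obtain $V\in W^{2,2}_{\rm loc}$.
\end{proof}

The following Carleman estimate is where the weights from Appendix~\ref{app:weights} enter.

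\begin{lemma}\label{lem:carleman}
Let $0<\delta<1$ and $\mathcal A=\{\delta\le|z|\le1\}$. There is $C$ such that the following holds for all $N\ge Ck\log k$. If $v\in W^{2,2}(\mathbb R^2;H)$ and $E\ge0$ are supported in $\mathcal A$ and
\[
 |\Delta v|\le b|\nabla v|+C_*(k^{3/2}+m^2)|v|+E,
\]
then
\[
 \big\||z|^{-N}v\big\|_2\le e^{Ck\log^2k}\big\||z|^{-N}E\big\|_2 .
\]
\end{lemma}

\begin{proof}
Put $\Gamma=8(1+3C_*)^2$ and $f=\Gamma(b^2+m^2)1_{\mathcal A}$. Then $\|f\|_1\lesssim k$, and $\|f\|_{p_0}\le k^C$ for $p_0=\min(q_1/2,3/2)$. Proposition~\ref{prop:weight}, applied with a constant multiple of $k$, gives $\Psi\in W^{2,p_0}_{\rm loc}(\mathbb C\setminus\{0\})$ such that on $\mathcal A$,
\begin{equation}\label{eq:weightprops}
\begin{gathered}
 \Delta\Psi\ge\Gamma(b^2+m^2),\qquad \Delta\Psi+|\nabla\Psi|^2\ge k^2,\\
 \big|\Psi+N\log|z|\big|\le Ck\log^2k .
\end{gathered}
\end{equation}
Write $\|\cdot\|$ for the norm of $L^2(e^{2\Psi})$. We use the classical inequalities
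\begin{align}
 \int\Delta\Psi\,|\nabla v|^2e^{2\Psi}&\le\tfrac12\|\Delta v\|^2,\label{eq:C1}\\
 \int(\Delta\Psi+|\nabla\Psi|^2)|v|^2e^{2\Psi}&\le\|\nabla v\|^2.\label{eq:C2}
\end{align}
To check them, let $\Psi$ and $v$ be smooth, with $v$ real-valued. The operator $D=\bar\partial-\bar\partial\Psi$ satisfies $D^*D-DD^*=\frac12\Delta\Psi$. Applying this to $e^\Psi\partial v$ gives \eqref{eq:C1}, since $|\partial v|=\frac12|\nabla v|$ and $\bar\partial\partial=\frac14\Delta$. For \eqref{eq:C2}, put $\varphi=e^\Psi v$, expand $|\nabla\varphi-\varphi\nabla\Psi|^2$ and integrate the cross term by parts. By summing over components and mollifying, both inequalities extend to our $\Psi$, and to $v\in W^{2,2}$ and $v\in H^1$ respectively. Here we use that $\Psi$ is continuous, that $\Delta\Psi$ and $|\nabla\Psi|^2$ are in $L^{p_0}$ near $\mathcal A$, and that $H^1\subset L^t$ for $2\le t<\infty$.

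By \eqref{eq:weightprops}, $\Delta\Psi+|\nabla\Psi|^2\ge4m^2+k^2/2$. Applying \eqref{eq:C2} to $mv$ and using $|\nabla m|\le m^2$, we get
\[
 4\|m^2v\|^2+\tfrac12k^2\|mv\|^2\le2\|m\nabla v\|^2+2\|m^2v\|^2 .
\]
Since $m^2\ge k$, it follows that $\|(k^{3/2}+m^2)v\|\le3\|m\nabla v\|$. By \eqref{eq:C1}, both $\|b\nabla v\|$ and $\|m\nabla v\|$ are at most $\Gamma^{-1/2}\|\Delta v\|$. Therefore
\[
 \|\Delta v\|\le(1+3C_*)\Gamma^{-1/2}\|\Delta v\|+\|E\|\le\tfrac12\|\Delta v\|+\|E\| .
\]
Thus $\|v\|\lesssim\|\Delta v\|\le2\|E\|$, and the last bound in \eqref{eq:weightprops} finishes the proof.
\end{proof}

\begin{theorem}\label{thm:threediscs}
Assume \eqref{eq:localhyp}, and let $\theta>2p/(3p-1)$ and $0<s<t<1$. There are $C$ and $\kappa\in(0,1)$ such that, for $\Lambda\ge1$, every bounded solution $U\in H^1_{\rm loc}(B_1;H)$ of \eqref{eq:system} satisfies
\[
 \sup_{B_t}|U|\le e^{C\Lambda^\theta}\Big(\sup_{B_s}|U|\Big)^{\kappa}\Big(\sup_{B_1}|U|\Big)^{1-\kappa}.
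\]
\end{theorem}

\begin{proof}
Let $\alpha=\sup_{B_s}|U|$ and $\beta=\sup_{B_1}|U|$, and fix $t<t_1<t_2<t_3<1$. Take a smooth cut-off $\chi$ equal to $1$ on $\{s/2\le|z|\le t_2\}$ and supported in $\{s/4\le|z|\le t_3\}$. With $V$ from Lemma~\ref{lem:multiplier}, the function $v=\chi V$ satisfies the hypothesis of Lemma~\ref{lem:carleman} with $\delta=s/4$ and
\[
 E=C\big(|\nabla U|+(1+b)|U|\big)1_{\operatorname{supp}\nabla\chi}.
\]
We use Caccioppoli's inequality, bounding the potential term by $\Lambda\|w\|_1\sup|U|^2$. It shows that $E$ has $L^2$ norm at most $k^C\alpha$ on $\{s/4\le|z|\le s/2\}$, and at most $k^C\beta$ on $\{t_2\le|z|\le t_3\}$. Since also $|U|\le\alpha$ on $B_{s/2}$, we obtain
\[
 \|U\|_{L^2(B_{t_1})}\le e^{Ck\log^2k}\big((4/s)^N\alpha+(t_1/t_2)^N\beta\big)
\]
for all $N\ge N_0=Ck\log k$.

If $\alpha=0$, let $N\to\infty$. Otherwise put $\ell=\log(4t_2/(st_1))$ and take $N=N_0+\ell^{-1}\log(\beta/\alpha)$. Both terms in the bracket are then at most $(4/s)^{N_0}\alpha^\kappa\beta^{1-\kappa}$, with $\kappa=\ell^{-1}\log(t_2/t_1)$. Finally, \eqref{eq:moser} on discs of radius $\Lambda^{-C}$ gives $\sup_{B_t}|U|\le\Lambda^{C'}\|U\|_{L^2(B_{t_1})}$.
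\end{proof}

\begin{remark}
The threshold $2p/(3p-1)$ is less than $1$ for every $p>1$. No such gain is possible if $w$ is a general measure. If $w$ is arc length on the unit circle, then $U=\min(|z|,1/|z|)^n\cos(n\arg z)$ solves $-\Delta U=2n\,wU$ and has maximum $1$, but $|U|\le2^{-n}$ on $B_{1/2}$.
\end{remark}

\section{The surface adapted to the operator}\label{sec:surface}

We now reduce the operator $L$ to the form studied in \S\ref{sec:disc}. The metric $g=\mu A^{-1}$ is conformal to $\nu A^{-1}$, which has determinant $1$. So (Q1) provides isothermal coordinates for $g$.

\begin{lemma}\label{lem:pullback}
Let $\mu,A$ satisfy \eqref{eq:elliptic} and \eqref{eq:det} on a bounded planar domain $\Omega$. Let $\rho\colon\Omega\to\Omega^*$ be a quasiconformal map onto a bounded domain, with $d\rho^*d\rho=J_\rho\,\nu A^{-1}$. Put $J=J_{\rho^{-1}}$ and
\[
 \nu^*=\nu\circ\rho^{-1},\qquad w=(\mu\circ\rho^{-1})J .
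\]
Then for $u=v\circ\rho$ with $v\in H^1_{\rm loc}(\Omega^*)$,
\begin{equation}\label{eq:pullback}
 \int_\Omega\langle A\nabla u,\nabla u\rangle=\int_{\Omega^*}\nu^*|\nabla v|^2,
 \qquad \int_\Omega|u|^2\mu=\int_{\Omega^*}|v|^2w .
\end{equation}
If $J\in L^p(\Omega^*)$ with $p>1$, then $w\in L^p(\Omega^*)$ and $\nu^*\in W^{1,q^*}(\Omega^*)$ for some $q^*>2$.
\end{lemma}

\begin{proof}
We have $\nabla u=d\rho^*(\nabla v\circ\rho)$ and $d\rho\,A\,d\rho^*=J_\rho\,\nu I$, so \eqref{eq:pullback} follows by changing variables. Moreover
\[
 |\nabla\nu^*|\lesssim\big[(|\nabla\nu|\circ\rho^{-1})J^{1/q}\big]\,J^{1/2-1/q},
\]
and the bracket is in $L^q$. By H\"older's inequality the product is in $L^{q^*}$, where $1/q^*=1/q+(1/2-1/q)/p<1/2$.
\end{proof}

\begin{lemma}\label{lem:surface}
Assume \eqref{eq:elliptic} and \eqref{eq:det}. Then $L$ has discrete spectrum. Moreover, there are $p>1$ and a closed connected surface $M$ with an atlas, containing $X$ as an open subset, with the following property. Every $H$-valued $U$ in the domain of $L$ with $LU=\Lambda SU$ extends to a continuous function on $M$ which solves an equation \eqref{eq:system} in each chart. Its coefficients depend only on $\mu$, $A$ and the chart, and satisfy \eqref{eq:localhyp} locally. In case (I), any $1<p<K/(K-1)$ is allowed.
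\end{lemma}

\begin{proof}
In case (I) we take $M=X$ with a new atlas. In a smooth isothermal chart for the background metric, $A$ keeps its eigenvalues and $\mu$ is multiplied by a smooth positive factor. We compose this chart with the map $\rho$ from (Q1), and apply (Q2) to $\rho^{-1}$. Polarising \eqref{eq:pullback} gives the equation. Discreteness of the spectrum is Rellich's theorem.

In case (II), extend $\nu A^{-1}$ by the identity outside $X$ and apply (Q1). Composing with a conformal map, by Koebe's theorem, we obtain a map $\rho\colon X\to X^*$ as in Lemma~\ref{lem:pullback}, where $X^*$ is a bounded domain whose boundary consists of finitely many disjoint circles. By (Q3) and (Q2), $J\in L^p(X^*)$ for some $p>1$.

A function with gradient in $L^2(X^*)$ belongs to $H^1(X^*)$, and $H^1(X^*)$ embeds compactly in $L^2(X^*,w)$. Hence \eqref{eq:pullback} identifies $H^1(X)$ with $H^1(X^*)$, and $L$ has discrete spectrum. Since compact supports are preserved, it also identifies $H^1_0(X)$ with $H^1_0(X^*)$.

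Let $M$ be the double of $X^*$. A chart at a boundary point is obtained by a M\"obius map taking the circle to the real axis, followed by reflection. Extend $\nu^*$ and $w$ evenly, which preserves \eqref{eq:localhyp}. Extend $U$ oddly in the Dirichlet case and evenly in the Neumann case. Splitting test functions into odd and even parts shows that the equation holds across the axis.

In both cases $U$ is continuous, being an $H^1$ solution of a system with scalar principal part and potential in $L^p$, $p>1$.
\end{proof}

\begin{theorem}\label{thm:global}
Assume \eqref{eq:elliptic} and \eqref{eq:det}, let $p$ be as in Lemma~\ref{lem:surface}, and let $\theta>2p/(3p-1)$. For every non-empty open set $O\subseteq X$ there is $C$ such that
\[
 \sup_X|U|\le e^{C\Lambda^\theta}\sup_O|U|
\]
whenever $LU=\Lambda SU$ and $\Lambda\ge1$.
\end{theorem}

\begin{proof}
Call an open set $G\subseteq M$ \emph{good} if there are $C$ and $\kappa\in(0,1]$ such that all these solutions satisfy
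\[
 \sup_G|U|\le e^{C\Lambda^\theta}\Big(\sup_O|U|\Big)^\kappa\Big(\sup_M|U|\Big)^{1-\kappa}.
\]
The set $O$ is good, and finite unions of good sets are good. Let $x$ belong to the closure of the union of all good sets. In a chart at $x$ we can find a relatively compact disc $B(y,2r)$ such that $x\in B(y,r)$ and $y$ lies in a good set. Some small disc centred at $y$ is then good, and Theorem~\ref{thm:threediscs}, rescaled, shows that $B(y,r)$ is good.

So the union of all good sets is open and closed, and equals $M$. By compactness $M$ is itself good. Dividing by $(\sup_M|U|)^{1-\kappa}$ proves the claim.
\end{proof}

\section{Sums of eigenfunctions and null controls}\label{sec:control}

A sum of eigenfunctions $u$ solves no equation of the form \eqref{eq:system}, but the sequence of its powers $L^ju$, suitably normalised, does. To estimate these powers on $\omega$ in terms of $u$, we use finite speed of propagation.

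\begin{theorem}\label{thm:spectral}
Let $X$ be as in (I) or (II), assume \eqref{eq:elliptic} and \eqref{eq:det}, and let $\omega\subseteq X$ be a non-empty open set. There are $\theta<1$ and $C$ such that
\[
 \|u\|_{L^2(X)}\le e^{C\Lambda^\theta}\|u\|_{L^2(\omega)}
\]
for all $\Lambda\ge1$ and all sums $u$ of eigenfunctions of $L$ with eigenvalues at most $\Lambda$. In case (I), every $\theta>2K/(2K+1)$ is allowed.
\end{theorem}

\begin{proof}
Fix $2p/(3p-1)<\theta_1<\theta<1$, with $p$ from Lemma~\ref{lem:surface}. In case (I), the lower bound tends to $2K/(2K+1)$ as $p\to K/(K-1)$. We may assume that $u$ is real and $\Lambda$ is large. Choose non-empty open sets $O\Subset\omega'\Subset\omega$, and $c$ as in \eqref{eq:speed}. For an even integer $n\ge\sqrt\Lambda$, put
\[
 \varphi(\lambda)=\Big(\frac{\sin(c\sqrt\lambda/n)}{c\sqrt\lambda/n}\Big)^n,
 \qquad U=\big((2\Lambda)^{-j}L^j\varphi(L)u\big)_{j\ge0}.
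\]
Let $S$ be the backward shift on $\ell^2$. Let $H$ be the span of its eigenvectors $((\lambda/2\Lambda)^j)_{j\ge0}$, where $\lambda$ runs over the eigenvalues of $L$ in $[0,\Lambda]$. Then $H$ is finite-dimensional, $U$ takes values in $H$, and $LU=2\Lambda SU$.

Since $\sin x/x\ge e^{-x}$ on $[0,1]$, the component $j=0$ gives $\|U\|_{L^2(X)}\ge e^{-\sqrt\Lambda}\|u\|_{L^2(X)}$. We apply Theorem~\ref{thm:global}, and then \eqref{eq:moser} on discs of radius comparable to $\Lambda^{-1/2}$. As $\theta_1>1/2$, this yields
\begin{equation}\label{eq:lower}
 \|u\|_{L^2(X)}\le e^{C_1\Lambda^{\theta_1}}\|U\|_{L^2(\omega')},
\end{equation}
with $C_1$ independent of $n$.

For $j<n/2$, the function $\xi\mapsto\xi^{2j}\varphi(\xi^2)$ is even, integrable on $\mathbb R$, bounded there by $(n/c)^{2j}$, and entire of exponential type $c$. Its Fourier transform is thus supported in $[-c,c]$. By \eqref{eq:speed}, the functions $L^j\varphi(L)u$ and $L^j\varphi(L)(1_\omega u)$ agree on $\omega'$. Hence
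\[
 \|L^j\varphi(L)u\|_{L^2(\omega')}\le(n/c)^{2j}\|u\|_{L^2(\omega)} .
\]
For $j\ge n/2$, the $j$th component of $U$ has norm at most $2^{-j}\|u\|_{L^2(X)}$. Altogether
\[
 \|U\|_{L^2(\omega')}\le n(n/c)^n\|u\|_{L^2(\omega)}+2^{1-n/2}\|u\|_{L^2(X)} .
\]
Insert this in \eqref{eq:lower}, with $n\eqsim\Lambda^{\theta_1}$ so large that $e^{C_1\Lambda^{\theta_1}}2^{1-n/2}\le1/2$. The last term is absorbed, and the theorem follows since $n\log n\lesssim\Lambda^\theta$.
\end{proof}

\begin{cor}\label{cor:control}
Under the hypotheses of Theorem~\ref{thm:spectral}, there are $\gamma$ and $C$ with the following property. For all $0<T\le1$ and $y_0\in L^2(X)$ there is a control $f$ with
\[
 \|f\|_{L^2((0,T)\times\omega)}\le\exp(CT^{-\gamma})\|y_0\|_{L^2(X)}
\]
such that the solution of \eqref{eq:heat} satisfies $y(T)=0$. In case (II) this holds with either Dirichlet or Neumann conditions. In case (I), every $\gamma>2K$ is allowed.
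\end{cor}

\begin{proof}
Theorem~\ref{thm:spectral} gives \eqref{eq:obs}. Let $\gamma=\theta/(1-\theta)$. Then the linear functional
\[
 \big(1_\omega e^{-(T-t)L}u\big)_{0<t<T}\longmapsto-\langle e^{-TL}u,y_0\rangle
\]
is well defined and has norm at most $\exp(CT^{-\gamma})\|y_0\|$. Represent it by $f\in L^2((0,T)\times\omega)$ with the same bound. Duhamel's formula gives $\langle u,y(T)\rangle=0$ for all $u\in L^2(X)$.
\end{proof}

\begin{example}[Measurable metrics]
Let $g$ be a measurable Riemannian metric on a closed connected surface, bounded above and below by multiples of a smooth one. Its Laplace--Beltrami operator has $\mu=\sqrt{\det g}$ and $A=\mu g^{-1}$, so $\nu=1$. Its heat equation is therefore null controllable from every non-empty open set in every positive time.
\end{example}

\begin{example}[Polycrystals]
Let $A(x)=Q(x)A_0Q(x)^*$, where $A_0$ is a constant positive definite matrix and $Q$ is a measurable field of rotations. This describes a planar material made of differently oriented grains of one crystal. The determinant is constant, so Corollary~\ref{cor:control} applies. There may be infinitely many grains, with boundaries of any shape that meet each other and $\partial X$ in any way.
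\end{example}

\begin{example}[Rough boundaries]
For $A=I$ and $\mu=1$ we obtain null controllability of the usual heat equation, with Dirichlet or Neumann conditions, on every bounded planar Lipschitz domain and on the von Koch snowflake. Here $w=|(\rho^{-1})'|^2$ comes from a conformal map, and records only the roughness of the boundary.
\end{example}

\begin{remark}
Hypothesis \eqref{eq:det} is needed in Lemma~\ref{lem:multiplier}, where $\nabla\nu$ is part of the drift. Our method does not cover a scalar conductivity $A=\nu I$ with $\nu$ only measurable, and to our knowledge that case remains open.
\end{remark}

\appendix
\section{Subharmonic weights with large gradient}\label{app:weights}

For a function $f$ with compact support in $\mathbb C\setminus\{0\}$, write
\[
 P_f(z)=\frac1{2\pi}\int\log|z-\zeta|\,f(\zeta)\,d\zeta,\qquad \Psi_f=-N\log|z|+P_f ,
\]
so that $\Delta\Psi_f=f$ away from the origin. The first lemma says that most of the mass of $f$ cannot sit where $\nabla\Psi_f$ is small, unless the gradient is very large on the rest.

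\begin{lemma}\label{lem:entropy}
Let $f\ge0$ be H\"older continuous, with compact support in $\mathbb C\setminus\{0\}$, and assume that $Q=\frac1{2\pi}\int f<N$. Then
\[
 \int f\,\log\frac{|z|\,|\nabla\Psi_f|}{N-Q}\ge0 .
\]
\end{lemma}

\begin{proof}
Consider $\psi(x,y)=\Psi_f(e^{x+iy})$ on the flat cylinder $\mathbb R\times(\mathbb R/2\pi\mathbb Z)$. It is a $C^2$ subharmonic function with $|\nabla\psi|=|z||\nabla\Psi_f|$, and the measure $\Delta\psi\,dx\,dy$ corresponds to $f\,dz$. The gradient $\nabla\psi$ tends to $(-N,0)$ as $x\to-\infty$ and to $(-(N-Q),0)$ as $x\to+\infty$. The Hessian decays exponentially at both ends. In particular the level sets of $\psi$ are compact.

Where $\nabla\psi\ne0$, let $\mathbf n=\nabla\psi/|\nabla\psi|$ and $\psi_{\mathbf{nn}}=\langle D^2\psi\,\mathbf n,\mathbf n\rangle$. Apply the divergence theorem to $\frac12\log(|\nabla\psi|^2+\varepsilon)\nabla\psi$ and let $\varepsilon\to0$. Monotone convergence in the first term and dominated convergence in the second give
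\begin{multline}\label{eq:flux}
 \int\Delta\psi\,\log|\nabla\psi|+\int_{\{\nabla\psi\ne0\}}\psi_{\mathbf{nn}}\\
 =2\pi\big(N\log N-(N-Q)\log(N-Q)\big).
\end{multline}
We have $\psi_{\mathbf{nn}}=\Delta\psi-\varkappa|\nabla\psi|$, where $\varkappa=\dv\mathbf n$ is the curvature of the level curves. The function $\varkappa|\nabla\psi|$ is bounded by $|D^2\psi|$, and so is integrable. By the coarea formula,
\[
 \int_{\{\nabla\psi\ne0\}}\varkappa|\nabla\psi|=\int_{\mathbb R}\int_{\{\psi=t\}}\varkappa\,ds\,dt .
\]

By Sard's theorem, almost every level set is a finite union of simple closed $C^2$ curves on which $\nabla\psi\ne0$. If such a curve bounds a disc, then $\psi\le t$ in that disc by the maximum principle. So $\mathbf n$ points outwards and the total curvature is $2\pi$. Otherwise the curve bounds an annulus together with a distant closed geodesic, and its total curvature is $0$ by the Gauss--Bonnet theorem.

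Hence the second integral in \eqref{eq:flux} is at most $\int\Delta\psi=2\pi Q$. It follows that
\[
 \int\Delta\psi\,\log|\nabla\psi|\ge2\pi\int_{N-Q}^N\log s\,ds\ge2\pi Q\log(N-Q).\qedhere
\]
\end{proof}

\begin{prop}\label{prop:weight}
Let $0<\delta<1$, $1<p_0<2$ and $\beta\ge2$. There is $C=C(\delta,p_0,\beta)$ with the following property. Let $k\ge2$, and let $f\ge0$ be supported in $\mathcal A=\{\delta\le|z|\le1\}$, with $\|f\|_1\le k$ and $\|f\|_{p_0}\le k^\beta$. For every $N\ge Ck\log k$ there is $\Psi\in W^{2,p_0}_{\rm loc}(\mathbb C\setminus\{0\})$ such that almost everywhere on $\mathcal A$,
\[
 \Delta\Psi\ge f,\qquad \Delta\Psi+|\nabla\Psi|^2\ge k^2,\qquad
 \big|\Psi+N\log|z|\big|\le Ck\log^2k .
\]
\end{prop}

\begin{proof}
Let $\mathcal A'=\{\delta/2<|z|<2\}$, and take $\chi\in C_c^\infty(\mathcal A')$ with $0\le\chi\le1$ and $\chi=1$ on $\mathcal A$. We first treat $f\in C_c^\infty(\mathcal A')$ satisfying the two norm bounds.

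\emph{Step 1: a logarithmic bound.} Let $0\le h\le k^2\chi$ and $P=P_{f+h}$. Then $\|\nabla P\|_{L^2(B_2)}\lesssim\|f+h\|_{p_0}\lesssim k^\beta$. We claim that
\begin{equation}\label{eq:logbound}
 \int f\log(2+|\nabla P|)\le C_0k\log k .
\end{equation}
For a large constant $\gamma$, the set where $|\nabla P|\le k^\gamma$ contributes at most $Ck\log k$. Let $G$ be its complement in $B_2$, and let $p_0'$ be the exponent dual to $p_0$. On $G$ we have $\log(2+|\nabla P|)\lesssim|\nabla P|^{1/p_0'}$. So $G$ contributes at most
\[
 C\|f\|_{p_0}\Big(\int_G|\nabla P|\Big)^{1/p_0'}\lesssim k^\beta k^{(2\beta-\gamma)/p_0'},
\]
which is bounded if $\gamma$ is large. This proves \eqref{eq:logbound}.

\emph{Step 2: a fixed point.} Put $\Gamma=2C_0k\log k$. Let $\mathcal C$ be the closed convex set of continuous functions $h$ with $0\le h\le k^2\chi$ and $\int h\le\Gamma$, with the supremum norm. For $h\in\mathcal C$ define
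\[
 h^\sharp=\chi\,\big(k^2-|\nabla\Psi_{f+h}|^2\big)_+,\qquad
 \mathcal Th=\frac{\Gamma\,h^\sharp}{\max(\Gamma,\int h^\sharp)} .
\]
The map $h\mapsto\nabla P_h$ is bounded from $L^\infty(B_2)$ to $C^{1/2}(\overline{B_2})$. Hence $\mathcal T\colon\mathcal C\to\mathcal C$ is continuous, and its range is bounded in $C^{1/2}$. Schauder's theorem gives a H\"older continuous fixed point $h$. Set $P=P_{f+h}$ and $\Psi=\Psi_{f+h}$.

\emph{Step 3: the fixed point is not truncated.} Choose $C$ so large that $N\ge4ek$ and $N\ge k+\Gamma$. Then $\frac1{2\pi}\int(f+h)\le N/2$, and Lemma~\ref{lem:entropy} gives
\[
 \int(f+h)\log\frac{2|z||\nabla\Psi|}{N}\ge0 .
\]
Where $h>0$ we have $|\nabla\Psi|<k$, so the logarithm is at most $\log(4k/N)\le-1$. On all of $\mathcal A'$ it is at most $\log(2+|\nabla P|)$. Thus \eqref{eq:logbound} yields $\int h\le\Gamma/2$. If $\int h^\sharp\ge\Gamma$, we would have $\int h=\Gamma$. Therefore $h=h^\sharp$, and on $\mathcal A$,
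\begin{equation}\label{eq:poisson}
 \Delta\Psi=f+(k^2-|\nabla\Psi|^2)_+ .
\end{equation}
This gives the first two inequalities.

For the third, let $z\in\mathcal A$ and split the integral defining $P(z)$ at $|z-\zeta|=k^{-\gamma}$. The outer part is at most $C(k+\Gamma)\log k$ in absolute value. The inner part is at most $Ck^\beta\|\log|\cdot|\|_{L^{p_0'}(B(0,k^{-\gamma}))}$, which is bounded if $\gamma$ is large. So $|P|\le Ck\log^2k$ on $\mathcal A$.

\emph{Step 4: general $f$.} Mollify to get $0\le f_n\in C_c^\infty(\mathcal A')$ with the same norm bounds and $f_n\to f$ in $L^{p_0}$. The corresponding potentials $P_{f_n+h_n}$ are bounded in $W^{2,p_0}_{\rm loc}$. A subsequence converges weakly in this space, and therefore locally uniformly and strongly in $H^1_{\rm loc}$. Equation \eqref{eq:poisson} and the bound on $P$ pass to the limit.
\end{proof}

\end{document}
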